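\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fd}{\mathfrak d}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\DeclareMathOperator{\dv}{div}

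\title{Nonlinear wave-damping structure of Vlasov--Poisson\\
near the Maxwellian in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping near the homogeneous Maxwellian for the
unscreened Vlasov--Poisson system on $\R^3_x\times\R^3_v$. The disturbance is
small, smooth and localized, and carries no net charge, dipole moment or
current. No symmetry or analyticity is assumed. The electric field is the sum
of a weakly damped Klein--Gordon-type wave, of size $t^{-3/2}$, and a remainder
that decays faster. The distribution function scatters to free transport in
$L^\infty$. This carries the wave-damping decomposition of Bedrossian, Masmoudi
and Mouhot from the linearized equation to the full one.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}
\subsection{The problem at hand}

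In units where the plasma frequency and the thermal speed equal one, electrons
moving through a fixed uniform ion background obey
\begin{equation}\label{VP}
\left\{\begin{array}{l}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\\[1mm]
E=\nabla\Delta^{-1}\big(\int F\,dv-1\big),\\[1mm]
F(0,x,v)=\mu(v)+\eps f_{in}(x,v),\qquad \mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}.
\end{array}\right.
\end{equation}
The linearized dynamics is governed by the dispersion function
\[
D(z,k)=1+\int_0^\infty t\,e^{-zt-|k|^2t^2/2}\,dt .
\]
Landau \cite{La} found that two of its zeros approach the imaginary axis
extremely fast as $k\to0$. Glassey and Schaeffer \cite{GS} showed that this
prevents any algebraic decay of the electric energy on the line. Bedrossian,
Masmoudi and Mouhot \cite{BMM} described the linearized field in $\R^3$: it is a
barely damped Klein--Gordon-type wave plus a Landau-damped part. The linear
theory has since been developed for analytic equilibria \cite{HKNR2,IPWW2},
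general radial ones \cite{N1}, and compactly supported ones with rough edges
\cite{LNX}.

Nonlinear damping is known on the torus \cite{MV}, and in $\R^3$ with screening
\cite{BMM18,HKNR1}. In both settings the long waves are absent. For the Coulomb
force in the whole space it is known near the Poisson equilibrium, by work of
Ionescu, Pausader, Wang and Widmayer \cite{IPWW1}; see \cite{NWZ} for another
proof and \cite{IN} for two dimensions. The fat tail of that equilibrium damps
long waves at the rate $|k|$. T.~Nguyen \cite{N2} treated undamped waves for the
relativistic Vlasov--Klein--Gordon system with compactly supported equilibria.
The Maxwellian case of \eqref{VP} is listed as open in \cite{WXX}, and we know
of no later solution.

The difficulty is that the wave and all its derivatives decay only like
$t^{-3/2}$, while some particles travel at its phase velocity. Such a particle
receives a velocity kick of size $\eps/t$. After a further time $t$ it is
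displaced by $\eps$, an amount that does not decay.

\subsection{Main results}

We use the following facts from \cite[Lemmas 2.4 and 3.3]{BMM}. For small $k$,
$D(\cdot,k)$ has a zero $p(k)$, smooth in $k$, with $p(0)=i$, $\Re p\le0$,
$\Re p=O(|k|^\infty)$ and $(\Im p)^2=1+3|k|^2+O(|k|^4)$. If $\widehat U$ is
supported in a small fixed ball, then
\begin{equation}\label{disp}
\|e^{tp(-i\nabla)}U\|_{L^\infty}\les\br t^{-3/2}\|U\|_{L^1}.
\end{equation}

Let $f_{in}$ be real and smooth, with
$|\partial_{x,v}^\alpha f_{in}|\les_{\alpha,N}\br x^{-N}\br v^{n_\alpha}\mu(v)$
for all $\alpha,N$ and some numbers $n_\alpha$. Assume that
\begin{equation}\label{mom}
\iint f_{in}\,dx\,dv=0,\qquad \iint xf_{in}\,dx\,dv=\iint vf_{in}\,dx\,dv=0 .
\end{equation}

\begin{theorem}\label{T1}
There is an absolute constant $\kappa>0$ such that, for
$0<\eps\le\eps_0(f_{in})$, the system \eqref{VP} has a global classical
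solution with $E=E_{KG}+E_{LD}$, where:
\begin{itemize}
\item $E_{KG}=2\Re\,e^{tp(-i\nabla)}U$ is a \textbf{weakly damped
Klein--Gordon-type wave}, with $\widehat U$ supported near $k=0$,
$\|U\|_{L^1}\les\eps$, and
\[
\|E_{KG}(t)\|_{L^\infty}\les\eps\br t^{-3/2},\qquad
\|E_{KG}(t)\|_{L^2}\les\eps\,(\log(2+t))^{-3/4};
\]
\item $E_{LD}$ \textbf{decays faster}:
\[
\|E_{LD}(t)\|_{L^\infty}\les\eps\br t^{-3/2-\kappa},\qquad
\|E_{LD}(t)\|_{L^2}\les\eps\br t^{-\kappa}.
\]
\end{itemize}
If $E_{lin}$ is the field of the linearized equation with datum $f_{in}$, then
$E-\eps E_{lin}$ has a decomposition of the same kind, with $\eps^{1+\kappa}$
in place of $\eps$ in every bound.
\end{theorem}

\begin{theorem}\label{T2}
For this solution there is $f_\infty\in L^\infty_{x,v}$ such that
\[
\|F(t,x+tv,v)-\mu(v)-f_\infty(x,v)\|_{L^\infty_{x,v}}\les\eps\br t^{-1/7}.
\]
\end{theorem}

\begin{remark}
The last statement of Theorem \ref{T1} shows that the field described in
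\cite{BMM} is the leading term of the nonlinear field, uniformly in time. The
linear theorem needs only neutrality and polynomial decay in $v$. Our two
further conditions in \eqref{mom} remove the $|x|^{-3}$ tail of the field. They
hold, for instance, when $f_{in}(-x,-v)=f_{in}(x,v)$. We do not treat data that
violate them. The exponents $\kappa$ and $1/7$ are not meant to be sharp.
\end{remark}

\begin{remark}
The proof rests on two estimates for the nonlinear source. Proposition
\ref{Reg} propagates smoothness along the level sets of the phase of the wave,
with no control of size. Proposition \ref{Lip} is an $L^2$ Lipschitz bound that
gains a small power of time, and asks no such smoothness of the increment.
Interpolating between them closes the argument.

Several tools are borrowed. The Lagrangian formulation follows
\cite{BD,HKNR1,IPWW1}. The combination of moments in Section \ref{S:V} is that
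of \cite{NWZ,IN}. Time integrations by parts against the plasma oscillation
appear in \cite{BMM,IPWW1,N2}. Our vector fields imitate those of Klainerman
\cite{Kl}, Lemma \ref{dual} is a quantitative form of a standard fact on
Lagrangian distributions \cite{Ho}, and $\cX_T$ is a space of Bourgain type
\cite{Bo}. Lemma \ref{Kato} builds on $L^2$ velocity averaging \cite{GLPS} and
on the time inversion used in \cite{FOPW}. The final step is nonlinear
interpolation in the manner of Tartar \cite{Ta}.
\end{remark}

\subsection{Notation}

We write $P=(t,x)$, $\xi=(\tau,k)$, $\partial=\nabla_{t,x}$ and $\hat k=k/|k|$.
Functions of $t\ge0$ are extended by zero. The space-time Fourier transform is
$\cF$, and $\tilde g(z,k)=\int_0^\infty e^{-zt}\widehat g(t,k)\,dt$. The
parameters $T,\ell\ge1$ are dyadic when summed. Given $T$, we put
$z=1/T+i\tau$ and $[\xi]=|z|+|k|$.

The radial cutoff $\chi$ equals $1$ on the unit ball and vanishes outside the
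ball of radius $2$. The functions $\chi_T(t)$ form a dyadic partition of unity
on $[0,\infty)$, with supports in $[0.6T,1.8T]$, or in $[0,1.8]$ if $T=1$. The
$BV$ norm is the supremum plus the variation, so that
\begin{equation}\label{Young}
\Big|\int_Iqg\Big|\le\|g\|_{BV(I)}\sup_{J\subset I}\Big|\int_Jq\Big| .
\end{equation}

In exponents, $C$ is an absolute constant. It never depends on the number of
derivatives taken. We fix $\delta>0$ small compared with all absolute
constants, and set
\[
\theta=\delta^3,\qquad\lambda=10(\ell T)^\theta .
\]
Implicit constants may depend on $\delta$, $f_{in}$ and orders of derivatives,
and $\eps$ is chosen last. We write $A\lea B$ for $A\les T^{C\theta}B$. A
quantity is \emph{negligible} if it is $O((\ell T)^{-N})$ for every $N$.

By \emph{interpolation} we mean the following consequence of the
Gagliardo--Nirenberg inequality, used after rescaling. If all derivatives of $g$
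on a unit cube are $O((\ell T)^C)$, then for all $j$ and $\vartheta>0$,
\begin{equation}\label{interp}
\|g\|_{C^j}\les(\ell T)^{\vartheta}\|g\|_{L^2}+\text{negligible}.
\end{equation}

\section{Decomposition of the electric field}
\subsection{Volterra equation}\label{S:V}

For a given field $E$, let $F=\mu+f$ solve the first and third lines of
\eqref{VP}, and put $f_{lin}=-\int_0^tE(s,x-(t-s)v)\cdot\nabla\mu(v)\,ds$.
Define the source $\sigma[E]=(\sigma_0,\sigma_1,\sigma_2)$ by
\[
\sigma[E]=\int(1,v,v\otimes v)(f-f_{lin})\,dv
-\big(0,\,0,\,E\otimes E-\tfrac12|E|^2\mathrm{Id}\big).
\]
Suppose $E$ is a gradient, and let $\rho=\dv E$ and $e=\int f\,dv-\rho$. Since
$(\partial_t+v\cdot\nabla_x)(f-f_{lin})=-E\cdot\nabla_vf$,
\[
\partial_t\sigma_0+\dv\sigma_1=0,\qquad\partial_t\sigma_1+\dv\sigma_2=eE,\qquad
\tilde e=\tilde\sigma_0-D\tilde\rho .
\]
The first two identities give
$(z+|k|)^2\tilde\sigma_0=|k|^2(\mathfrak a\tilde\sigma+\mathfrak b)
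-ik\cdot\widetilde{eE}$, where
\[
\mathfrak a\sigma=\sigma_0-2i\hat k\cdot\sigma_1-\hat k\otimes\hat k:\sigma_2,
\qquad
\mathfrak b=\frac{(z+2|k|)\widehat\sigma_0(0,k)-ik\cdot\widehat\sigma_1(0,k)}
{|k|^2}.
\]
It is therefore enough to solve
\begin{equation}\label{fix}
\tilde E=-ik\,\fd^{-1}(\mathfrak a\tilde\sigma+\mathfrak b),\qquad
\sigma=\sigma[E],\qquad\text{where }\fd=(z+|k|)^2D .
\end{equation}
Indeed, \eqref{fix} implies
$e(t)=-\int_0^t(t-s)e^{-(t-s)|\nabla|}\dv(eE)(s)\,ds$, so $e=0$ by Gronwall's
inequality in $L^2_x$. Using $\sigma[0]$ in the first formula of \eqref{fix}
gives $\eps E_{lin}$.

We write $E=\dv_{t,x}B$, with
$\tilde B=(z+|k|)^{-1}(1,-i\hat k)\otimes\tilde E$. The first formula of
\eqref{fix} then reads $B=\cG\sigma+B_{in}$, where $\cG$ is a causal operator
and $B_{in}$ comes from $\mathfrak b$. By \eqref{mom}, $\mathfrak b/\eps$ is a
finite sum of Schwartz functions of $k$, each multiplied by a polynomial in
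$\hat k$ and by $1$ or $z+2|k|$.

\subsection{Lower bounds on the dispersion function}

We have $D=1+|k|^{-2}\mathcal Z(z/|k|)$ with
$\mathcal Z(\zeta)=\int_0^\infty se^{-\zeta s-s^2/2}ds$. Repeated integration by
parts shows two things. First, $(\zeta+1)^2\mathcal Z(\zeta)$ is a symbol of
order $0$ in $\Re\zeta\ge0$, with limit $1$ at infinity. Second, $D$ has bounded
derivatives of all orders for $k$ small, $z$ near $\pm i$ and $\Re z\ge-|k|$,
and there $D=1+z^{-2}-3|k|^2z^{-4}+O(|k|^4)$.

Since $D-1$ is homogeneous of degree $-2$, for $|k|\ll\tau$ we may write
\[
D(i\tau,k)=1-\Lambda^{-2}-i\gamma,\qquad
\gamma=\sqrt{\pi/2}\;|\tau|\,|k|^{-3}e^{-\tau^2/2|k|^2},
\]
where $\Lambda>0$ is smooth and homogeneous of degree $1$. We extend $\Lambda$
evenly in $\tau$. The set $\Lambda=1$ is $\tau=\pm\omega(k)$, with
$\omega=1+\frac32|k|^2+O(|k|^4)$. As $\partial_zD(i,0)=-2i$,
\begin{equation}\label{pole}
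p(k)-i\omega(k)=-\tfrac12\gamma(\omega(k),k)\,(1+o(1)),\qquad k\to0 .
\end{equation}

\begin{lemma}\label{Lw}
Let $\cW$ be a sufficiently small neighborhood of $\xi=(\pm1,0)$, and let
$w_T=|\fd|/\br\xi^2$. Outside $\cW$ we have $w_T\approx1$ and
$|\partial_\tau^j\partial_k^\alpha\fd^{-1}|\les
\br\xi^{-2}[\xi]^{-j}|k|^{-|\alpha|}$. In $\cW$,
\[
w_T\approx|\Lambda-1|+\gamma+1/T,
\]
and $j$ derivatives of $D$ tangent to the level sets of $\Lambda$ are
$O((\log2T)^{2j}w_T)$.
\end{lemma}

\begin{proof}
For $\Re\zeta>0$ we have
$\mathcal Z=\int v_1^2(\zeta^2+v_1^2)^{-1}\mu\,dv$. This is real only for real
$\zeta$, and then it is positive. On the imaginary axis $\Im\mathcal Z\neq0$
except at $0$, where $\mathcal Z=1$. So the only zeros of
$\fd=(z+|k|)^2+(\zeta+1)^2\mathcal Z(\zeta)$ with $\Re z\ge0$, limits included,
are $(z,k)=(\pm i,0)$. Compactness gives the bounds outside $\cW$.

Near $(1,0)$ and for $T$ large, $D=1-\Lambda^{-2}-i\gamma+T^{-1}d$, where $d$ is
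uniformly smooth and close to $-2i$. The two imaginary terms have the same sign,
which gives the size of $w_T$. Finally
$|\partial_\xi^j\gamma|\les|k|^{-3j}\gamma\les(\log2T)^{2j}(\gamma+1/T)$.
\end{proof}

Define
\[
\|R\|_{\cX_T}^2=\int w_T\big([\xi]^{-1}+[\xi]^{1/2}\big)|\cF R|^2\,d\xi,\qquad
\|B\|_T=\|\cF^{-1}([\xi]\tilde B)\|_{\cX_T}.
\]
Let $\cY_T$ be the dual of $\cX_T$, and put
$\|\sigma\|_{\cY_T^-}=\|\br\partial^{-1/8}\sigma\|_{\cY_T}$. These weights
change by a factor at most $C\br{T(\tau-\tau')}^C$ between $\tau$ and $\tau'$.
Hence multiplication by $h(t/T)$, $h\in C_c^\infty$, is bounded on each space.
If $\sigma$ is supported in $0\le t\le2T_0$ and $T_0\le4T$, then
\begin{equation}\label{res}
\|\cG\sigma\|_T\les\|e^{-t/T}\sigma\|_{\cY^-_T}
\les(\log2T)^{1/2}\|\sigma\|_{\cY^-_{T_0}} .
\end{equation}
The first inequality is a pointwise comparison of weights. For the second, the
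support condition gives $|\tilde\sigma|^2\les|\cF\sigma|^2*_\tau\phi$ with
$\phi=T_0\br{T_0\tau}^{-10}$, and Lemma \ref{Lw} gives
$w_T^{-1}*_\tau\phi\les(\log2T)\,w_{T_0}^{-1}$.

\subsection{Regularity along the phase of the wave}

Let $u=x/t$ and $\cC_r=\{t>0,\ |u|\le r\}$. Fix a small absolute $r>0$. On
$\cC_{6r}$ define
\[
\Theta(t,x)=\min_{q\text{ small}}\big(t\omega(q)+x\cdot q\big)
=t\big(1-\tfrac16|u|^2+O(|u|^4)\big).
\]
This function is radial in $x$ and homogeneous of degree $1$. Its differential
is $d\Theta=(\omega(q),q)$, where $u=-\nabla\omega(q)$. We call its level sets
\emph{leaves}, and use $(\Theta,u)$ as coordinates.

Relative to a cone $\cC\subset\cC_r$, the letter $\Gamma$ denotes any of the
fields $\partial_{u_j}$ (at fixed $\Theta$) on $\cC_{5r}$, and any of the fields
$P_i\partial_j$ outside $\cC$. A product of $j$ of them is written $\Gamma^j$.
The dual cone is $\cC_*=\{c\,d\Theta(P):c\in\R,\ P\in\cC\}$, with coordinates
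$\xi=\pm\Lambda(\omega(q),q)$. The fields $\Gamma_*$ are $\partial_{q_j}$ on
$(\cC_{5r})_*$ and $\xi_i\partial_{\xi_j}$ outside $\cC_*$. We take
$\cW\subset(\cC_{r/4})_*$. Each step of the proof widens the cone slightly, so
we set $\cC^K=\cC_{r(1-1/(2K))}$ for $K\ge1$.

\begin{definition}
Let $1\le K\le\ell$. A function $g$ is \emph{$(\ell,K)$-regular} if, for
$0\le t\le4T$, all $j,\beta,N$, and $\Gamma$ relative to $\cC^K$,
\begin{equation}\label{reg}
|\Gamma^j\partial^\beta g|\les(\ell T)^C\ell^jK^{|\beta|}
\big\langle x/(\ell\br t)\big\rangle^{-N}.
\end{equation}
It is \emph{dual $(\ell,K)$-regular} if
$|\Gamma_*^j\cF g|\les(\ell T)^C\ell^j\br{\xi/K}^{-N}$ relative to $\cC^K_*$.
\end{definition}

\begin{lemma}\label{dual}
If $g\in C^\infty(\R^4)$ is supported in $0\le t\le8T$ and satisfies
\eqref{reg} there, then it is dual $(2\ell K,2K)$-regular. Conversely, a dual
$(\ell,K)$-regular function satisfies \eqref{reg} with $N=0$ and parameters
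$(2\ell K,2K)$.
\end{lemma}

\begin{proof}
Split $g$ with a cutoff in $u$ that equals $1$ on $\cC^K$ and is supported in
$\cC^{3K/2}$. The outer part is regular under all $P_i\partial_j$, and $\cF$
turns these fields into $-\partial_{\xi_i}\xi_j$. For the inner part we claim
that, on its support,
\[
\Gamma_*e^{-iP\cdot\xi}=\sum_jc_j\,\partial_{u_j}e^{-iP\cdot\xi},
\]
with $c_j$ homogeneous of degree $0$ in $P$ and in $\xi$, and with $n$-th
angular derivatives $O(K^{n+1})$.

If $\xi\notin\cC_*^{2K}$, this holds because
$|\nabla_u(P\cdot\xi)|\gtrsim|P||\xi|/K$. In the dual chart,
$P\cdot\xi=\pm\Theta\Lambda H$ with $H=(\omega(q)+u\cdot q)/\Theta(1,u)$. Both
$\nabla_uH$ and $\nabla_qH$ vanish exactly on $u=-\nabla\omega(q)$, and both
have differentials of rank three. So each is a smooth matrix times the other,
and the claim follows.

Now integrate by parts in $u$. Each $\Gamma_*$ costs at most $\ell K$. Applying
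this to $\partial^\beta g$ gives the decay in $\xi/K$. The converse is the same
argument with $P$ and $\xi$ exchanged.
\end{proof}

\subsection{Atoms and their linear response}

Let $c_0>0$ be the absolute constant of Proposition \ref{Lip}, and let
$c_1=c_0/10$.

\begin{definition}
Let $\ell\ge T^{c_1}$ and $K=\ell^\delta$. An \emph{atom of type $(T,\ell)$} is
a real source $\sigma$, smooth on $t\ge0$ and supported in $|x|\le\ell T$,
$T/2\le t\le2T$ (or $0\le t\le2$ if $T=1$), such that
\[
\|\sigma\|_{\cY_T^-}\le\ell^{-9/4},\qquad
|\Gamma^j\partial^\beta\sigma|\le C_{j\beta}T^3\ell^jK^{|\beta|}
\quad\text{relative to }\cC^K .
\]
The set $\cS$ consists of all sums containing one atom of each type.
\end{definition}

The constants $C_{j\beta}$ depend only on $f_{in}$ and on the cutoffs and
mollifiers of Section \ref{S:fix}.

We have $\sigma[0]\in C\eps\cS$. Indeed, for $t\ge1$ it has the form
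$\eps t^{-3}h(1/t,x/t)$, with $h$ smooth and Schwartz in its second variable.
Thus $\|\chi_T\sigma[0]\|_{\cY_T}\les T^{1/2}\|\chi_T\sigma[0]\|_{L^2}
\les\eps T^{-1/2}$. The atoms are the successive differences of
$\chi(2x/\ell T)\chi_T\sigma[0]$, starting from $\ell\approx T^{c_1}$.

The symbol of $\cG$ is singular at $k=0$. We remove the singularity with the
causal multiplier
\[
m_\ell=m\Big(\frac{z}{(1+z)\ell|k|}\Big),\qquad m(w)=Q(w)e^{-\sqrt{1+w}},
\]
where $Q$ is the quadratic Taylor polynomial of $e^{\sqrt{1+w}}$ at $0$. In
$\Re w\ge0$ the function $m$ is smooth and rapidly decreasing, and
$1-m=O(|w|^3)$.

\begin{lemma}\label{atom}
Let $b=\cG\sigma$ for an atom of type $(T_0,\ell_0)$, or let $b=B_{in}/\eps$ and
$T_0=\ell_0=1$. Let $T\ge T_0/4$, $\ell\ge\ell_0$ and $K=\ell^\delta$. Then
$m_\ell b$ is $(\ell(K\lambda)^C,K\lambda)$-regular, and
\begin{equation}\label{sizes}
\|b\|_T\lea\ell_0^{-9/4},\qquad
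\|(1-m_\ell)b\|_T\lea\ell_0^{-1/2}\ell^{-5/2}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: regularity for $T_0\ge2$.}
Let $w$ be the argument of $m$. Since $|z|/|k|=\ell|w||1+z|$, the rapid decay of
$m$ and Lemma \ref{Lw} show that each $\Gamma_*$ applied to the symbol of
$m_\ell\cG$ costs at most $\ell\br\xi+(\log2T)^2$. Using Lemma \ref{dual} in
both directions gives \eqref{reg} with $N=0$ for $e^{-t/T}m_\ell b$, with first
parameter $\ell'=\ell(K\lambda)^C$.

In $|x|\ge t$ each $\partial_t$ then costs $\ell'/|x|$. The function vanishes
for $t\le0$, so Taylor's formula in $t$ supplies the factor $(\ell't/|x|)^N$.
This weight also allows us to remove $e^{-t/T}$.

\textbf{Step 2: regularity for $T_0=1$.}
Now $|x|\le\ell$ on the support of $\sigma$, so each $\partial_\xi$ on
$\tilde\sigma$ costs $\ell$. The same is true of the Schwartz factors of
$\mathfrak b$. At fixed $k$, each of $m_\ell$, $D^{-1}$, $(z+|k|)^{-1}$ and
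$z(z+|k|)^{-1}$ is the Laplace transform of a multiple of $\delta_0$ plus a
kernel whose $j$-th derivative is $O(\br k^{j+1})$ on $[0,4]$. For $D^{-1}$ this
follows from the Volterra equation for its kernel, and for $m_\ell$ from
holomorphy in $|z|\ge2$. Each $k$-derivative of their product costs $\ell$.
Hence
\begin{equation}\label{early}
|\partial^\beta m_\ell b|\les\ell^CK^{|\beta|}\br{x/\ell}^{-N},
\qquad0\le t\le4 .
\end{equation}

For $t\ge3$, insert $\chi(\tau/K\lambda)$ in the inversion integral. The part it
keeps is dual regular, so Lemma \ref{dual} applies. On the rest the multiplier
is a symbol in $\tau$, and the source lives in $t\le2$. Integration by parts in
$\tau$ and $k$ then gains $(tK\lambda)^{-N}\br{x/\ell}^{-N}$. The weight in
\eqref{reg} follows from Taylor's formula at $t=4$ and \eqref{early}.

\textbf{Step 3: sizes.}
The first bound is \eqref{res}. For the second, write
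\[
\|(1-m_\ell)b\|_T\les\big\|\,|1-m_\ell|\,|k|[\xi]^{-1}H\big\|_{L^2},
\]
where $H$ is $\tilde\sigma$ times the square root of the weight of $\cY_T^-$.
With $\varrho=|k|/|z|$, the factor in front of $H$ is
$\les\varrho\br{\ell\varrho}^{-3}$. This is $O(\ell^{-3})$ for
$\varrho\gtrsim1$, and its norm in $L^2(\varrho^2d\varrho)$ is
$O(\ell^{-5/2})$.

In the dual chart with $|\tau|\ge1/T$ we have $\varrho\approx|q|$. At fixed
$\Lambda$ the weight is comparable to a constant on $q$-balls of radius
$(\log2T)^{-2}$. Dual regularity and interpolation thus give
$\sup_q|H|\lea\ell_0^{3/2+C\delta}\|H\|_{L^2_q}$, up to a negligible error. This
region contributes $\lea\ell^{-5/2}\ell_0^{3/2+C\delta-9/4}$.

For $|\tau|\le1/T$ we use instead Bernstein's inequality in $k$ and the support
condition $|x|\le\ell_0T_0$. We do the same for $|\tau|\ge2$ when $T_0=1$; there
the factor is $\les|k|\br{\ell k}^{-3}$. For $B_{in}$, both bounds follow by
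integrating $|\tilde E|\les\eps|k|\br k^{-N}\br\tau/|\fd|$ directly.
\end{proof}

\section{Electric field estimates}
\subsection{Dispersive estimates}

\begin{lemma}\label{KS}
Let $b$ be $(\ell,K)$-regular and $\|b\|_T\le A$, where $A\ge(\ell T)^{-10}$.
For $T\le t\le2T$ (or $t\le2$ if $T=1$),
\[
\|\partial^\beta b(t)\|_{L^2}\les(K\lambda)^{C+|\beta|}A,\qquad
|\partial^\beta b|+\frac{|\Gamma\partial^\beta b|}{\min(\ell,\br P)}
\les(K\lambda)^{C+|\beta|}A\,\min\Big(1,\frac{\ell}{\br P}\Big)^{3/2}.
\]
\end{lemma}

\begin{proof}
By interpolation and the weight in \eqref{reg}, it suffices to bound $b$ itself
for $|x|\le\ell\lambda T$. Uniformly in $k$,
$\int w_T^{-1}([\xi]+[\xi]^{5/2})^{-1}d\tau\les\log2T$. So
$\|b(t)\|_{L^2}\les\lambda A$ by Cauchy--Schwarz. Interpolation in $x$ at scale
$1/K$ now settles the case $\br P\les\ell$. At scale $|P|/\ell$ it settles the
case $P\notin\cC_{2r}$.

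In the remaining case $|P|\approx T$. Multiply $b$ by a cutoff to $T/2<t<4T$,
and call the result $g$. It is dual $(\ell',2K)$-regular with $\ell'=2\ell K$.
Split $\cF g$ with a homogeneous cutoff, equal to $1$ on $(\cC_r)_*$ and
supported in the dual chart. In the outer part, frequencies
$|\xi|\ge\ell'\lambda/T$ are negligible by integration by parts. The others
contribute $\les(\ell'\lambda/T)^{3/2}A$ by Cauchy--Schwarz.

In the chart, let $a_\Lambda(q)$ be the amplitude at fixed $\Lambda$, including
the Jacobian in $q$. Since $\nabla^2\omega$ is invertible,
\[
\Big|\int e^{\pm i\Lambda(t\omega(q)+x\cdot q)}a_\Lambda\,dq\Big|
\les(\Lambda T)^{-3/2}\|\widehat{a_\Lambda}\|_{L^1}
\les(\Lambda T)^{-3/2}(\ell'\lambda)^{3/2}\|a_\Lambda\|_{L^2},
\]
up to a negligible error. Integrate against $\Lambda^3d\Lambda$. As
$w_T\gtrsim\min(1,|\Lambda-1|+1/T)$, Cauchy--Schwarz gives
$\int\Lambda^{3/2}\|a_\Lambda\|_{L^2}\,d\Lambda\les(\log2T)^{1/2}A$.
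\end{proof}

\begin{definition}
A field $E=\dv_{t,x}B$ is \emph{admissible} if, for $|\beta|\le6$ and $\Gamma$
relative to $\cC_r$,
\begin{equation}\label{adm}
|\partial^\beta B|\le C_1\eps\br P^{-3/2+\theta},\qquad
|\Gamma\partial^\beta B|\le C_1\eps\br P^{-6/5}.
\end{equation}
\end{definition}

This is a convex condition. The constant $C_1$ is fixed by the next result.

\begin{proposition}\label{Lin}
Let $\sigma\in\sigma[0]+\eps\cS$, and let $\sigma_{\le\ell}$ be the sum of its
atoms with $\ell_0\le\ell$. Let $E$ and $E^\ell$ be the divergences of
$\cG\sigma+B_{in}$ and $m_\ell(\cG\sigma_{\le\ell}+B_{in})$. Both fields are
admissible. The field $E^\ell$ is $(\ell(K\lambda)^C,K\lambda)$-regular with
$K=\ell^\delta$, and
\begin{gather*}
\|\chi(t/2T)E\|_{\cX_T}\lea\eps,\qquad
\|\chi(t/2T)(E-E^\ell)\|_{\cX_T}\lea\eps\ell^{-9/4},\\
|E|+|\nabla E|\les\eps\br t^C\br x^{-11/5}.
\end{gather*}
\end{proposition}

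\begin{proof}
By causality, only the $O(\log2T)$ values $T_0\le4T$ matter for $t\le4T$. So the
regularity and the $\cX_T$ bounds follow from Lemma \ref{atom}. Expand each
response as
\begin{equation}\label{tele}
b=m_{\ell_0}b+\sum_{\ell>\ell_0}(m_\ell-m_{\ell/2})b .
\end{equation}
By \eqref{sizes}, the terms of level $\ell$ have total size
$\lea\eps\ell^{-9/4}$. Apply Lemma \ref{KS} to each term and sum. For $E$ and
for every $E^\ell$ this gives
$|\partial^\beta B|\les\eps\br P^{-3/2+C\theta}$ and
$|\Gamma\partial^\beta B|\les\eps\br P^{-5/4+C\delta}$. The two lemmas hold
equally with any smaller $\theta>0$, so \eqref{adm} follows.

The terms of level $\ell$ decay rapidly for $|x|\ge\ell^{1+C\delta}T^2$, and
they are $\lea\eps\ell^{-9/4+C\delta}$ everywhere. This gives the last bound.
\end{proof}

\subsection{The field along a trajectory}

From here to the end of Section \ref{S:NL}, $E$ is any admissible field.

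Consider a curve $X(s)$ with $|\ddot X|\les\eps\br{s,X}^{-4/3}$. Its velocity
$v=\dot X$ varies by $O(\eps)$ in total. In the chart put
$\phi(s)=\Theta(s,X(s))$. Then
\begin{equation}\label{phi}
\phi'=\Theta_t+v\cdot\nabla\Theta,\qquad
\phi''=s^{-1}\nabla_u^2\Theta(1,u)[v-u,v-u]+O(\eps s^{-4/3}).
\end{equation}
If $|v|\le2$, then $\phi'\ge1/2$. If $|v|\ge1$, then $\dot u=(v-u)/s$, so $u$
crosses the chart once, along an almost straight segment. The crossing takes
place at comparable times $s$ and lasts $O(s/|v|)$. During it
$\phi''\approx-|v|^2/s$.

So the curve is tangent to a leaf at most once. At a tangency time $s_*$ we write
$u_*=u(s_*)$ and $k_*=\nabla_x\Theta(s_*,X(s_*))$. There
\[
|v|\gtrsim1/r,\qquad|k_*|\gtrsim1/|v|,\qquad|X-s_*v|\approx s_*|v| .
\]
If $s_*\ge1$ and $|u_*|\le2r$, the \emph{window} of the curve is
$\{|s-s_*|\le s_*^{2/3}\}$. Otherwise the window is empty.

\begin{lemma}\label{kick}
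Let $I$ be an interval, $d=\min_I\br{s,X(s)}$ and $|\beta|\le4$. Then
\[
\Big|\int_I\partial^\beta E(s,X(s))\,ds\Big|\les\eps d^{-1+\theta}.
\]
If $I$ avoids the window, the bound is $\eps d^{-7/6+\theta}$.
\end{lemma}

\begin{proof}
Split the integrand with a cutoff in $u$ that equals $1$ on $\cC_r$ and is
supported in $\cC_{3r/2}$. The outer part is $O(\eps\br P^{-11/5})$ by
\eqref{adm}, and contributes $\eps d^{-6/5}$.

In the inner part we may assume $s\approx S\ge2$, and then sum over dyadic $S$.
The vector $\phi'\partial_i-(\partial_i\Theta)\frac d{ds}$ is tangent to a leaf.
Hence, for a component $g$ of $\partial^\beta B$,
\[
\partial_ig=\frac{\partial_i\Theta}{\phi'}\frac{dg}{ds}
+O\Big(\frac{\br v\,|\Gamma g|}{s|\phi'|}\Big).
\]
Integrate the first term by parts. If the window is empty, then
$|\phi'|\gtrsim1$ on the support and the result is $O(\eps S^{-6/5})$. Otherwise
$\phi'$ is monotone and $|\phi'|\gtrsim|v|^2|s-s_*|/S$. The region
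$|s-s_*|\ge\Delta\ge1$ then contributes
$\les\eps S^{-1/2+\theta}/\Delta+\eps S^{-6/5}\log S$. Take $\Delta=S^{2/3}$ for
the second claim. For the first, take $\Delta=S^{1/2}$ and bound the remaining
integral by $\eps\Delta S^{-3/2+\theta}$.
\end{proof}

In particular, on $[0,t]$ a characteristic deviates from its tangent line at
time $t$ by a function $Y$ with $|Y'|\les\eps\br s^{-1+\theta}$.

\begin{lemma}\label{Hill}
Along a characteristic, let $Y'=Z+g$ and $Z'=(\nabla E)Y+h$ on $[0,t]$, where
$t\le4T$. Assume
\[
|Y(t)|+\br t|Z(t)|\le A,\qquad
|g(s)|+\sup_{s\le s'\le t}\Big|\int_s^{s'}h\Big|\le A/\br s .
\]
Then $|Y|+\br s|Z|\lea A$ on $[0,t]$.
\end{lemma}

\begin{proof}
Cut $[0,t]$ at dyadic times and at the ends of the window. On a piece $I$ with
$\br s\approx S$, let $Q=\sup_{J\subset I}|\int_J\nabla E|$. Lemma \ref{kick}
gives $|I|Q\les\eps$. By \eqref{Young}, $Z$ changes on $I$ by at most
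$Q\|Y\|_{BV(I)}+CA/S$, and we can absorb the part of $\|Y\|_{BV(I)}$ that comes
from this change.

So, going backward across $I$, the quantity $\mathcal H=|Y-sZ|+\br s|Z|$ becomes
at most $(1+CSQ)(\mathcal H+CA)$. Off the window $SQ\les\eps S^{-1/8}$, which is
summable. The window meets $O(1)$ pieces, and on them $SQ\les T^\theta$.
\end{proof}

Apply this to the $x$- and $v$-derivatives of the backward flow from $(t,x,v)$.
The derivatives of $X$ have $BV$ norms $\lea1$ and $\lea\br t$ respectively.
Along the characteristic, $\br{x-tv}\lea\br v\br{s,X}$. Since
$f=\mu(V(0))-\mu(v)+\eps f_{in}(X(0),V(0))$, Lemma \ref{kick} and \eqref{Young}
give
\begin{equation}\label{fb}
|f_{lin}|+|f|+|\nabla_xf|+\br t^{-1}|\nabla_vf|
\lea\eps\,\mu(v)^{1-\theta}\br{x-tv}^{-1},\qquad t\le4T .
\end{equation}

Let $a\gg\delta$ be a small absolute constant, fixed in Section \ref{S:Lip}. We
write $A\les_aB$ for $A\les T^{Ca}B$. A characteristic is \emph{distant} if
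$|X(0)|\gtrsim T^{1-a}$ and its speed is $\les T^\theta$. It then satisfies
$T\les_a\br{s,X}$ at all times.

Let $Y$ be its deviation from one of its tangent lines. On $[0,8T]$ we have
$|Y'|\les_aT^{-1}$. By \eqref{phi}, the tangency times of the curves
``line $+\,hY$'', $0\le h\le1$, differ by $\les_a1$. So there is one interval
$\cJ$, of length $\les T^{2/3}$, such that along all these curves, for
$I\subset[0,4T]$,
\begin{equation}\label{dk}
\Big|\int_I\partial^\beta E\Big|\les_aT^{-1},\qquad
\Big|\int_I\partial^\beta E\Big|\les_aT^{-7/6}\quad\text{if }I\cap\cJ=\emptyset.
\end{equation}
Repeat the proof of Lemma \ref{Hill} on the three pieces cut out by $\cJ$. For
$W''=(\nabla E)W+h$, or the transposed equation, this gives on $[0,4T]$
\begin{equation}\label{dH}
\sup\big(|W|+T|W'|\big)\les_a|W(0)|+T|W'(0)|+T\sup_I\Big|\int_Ih\Big| .
\end{equation}

\begin{lemma}\label{Mom}
If $t\approx T$ and $g$ is supported in $|v|\les T^\theta$, then
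$\big|\int fg(v)\,dv\big|\lea T^{-1-2a}\|g\|_{C^1}$.
\end{lemma}

\begin{proof}
First consider $f_{lin}$. Along a line, $E$ is a total $s$-derivative of a
component of $B$ plus $x$-derivatives of components of $B$. For $t-s\ge1$,
replace $\nabla_x$ by $-(t-s)^{-1}\nabla_v$ and integrate by parts. Since
$\int_{|v|\les T^\theta}|B(s,x-(t-s)v)|\,dv\lea T^{-3/2}$, the moment of
$f_{lin}$ is $\lea T^{-3/2}$.

For $f-f_{lin}$, the set $|x-tv|\le T^{1-a}$ contributes $\lea T^{-1-2a}$ by
\eqref{fb}. Elsewhere the characteristic is distant. Up to $O_a(T^{-2})$,
$f-f_{lin}$ is $-\nabla\mu$ times
\[
\int_0^1\!\!\int_0^t\nabla E\big(s,x-(t-s)v+hY\big)\,Y\,ds\,dh .
\]
From the start of $\cJ$ up to time $t$ we have $\|Y\|_{BV}\les_aT^{-1/6}$, and
before that $\|Y\|_{BV}\les_a1$. By \eqref{dk} and \eqref{Young} the integral is
$\les_aT^{-7/6}$.
\end{proof}

\section{Estimates on the nonlinear source}\label{S:NL}
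\subsection{Propagation of regularity}

\begin{proposition}\label{Reg}
Let $E$ be admissible and $(\ell,K)$-regular, and put $M=K\lambda$.
\begin{itemize}
\item[(a)] For $t\le3T$ we have
$|\partial^\beta\sigma[E]|\les(\ell T)^C(K\lambda^C)^{|\beta|}$.
\item[(b)] Let $T\ge16$ and $T/2\le t\le2T$. For $|x|\ge\ell\lambda^2T$, the
source is negligible and rapidly decreasing in $x$. Let $P(\eta)$ be a curve in
$|x|\les\ell\lambda^2T$ with $|\partial_\eta^jP|\les|P|$. Assume it lies in one
leaf of $\cC_{2r}$, or outside $\cC^{8K}$. Then
$|\partial_\eta^j\,\sigma[E](P(\eta))|\les(\ell T)^C(\ell M^C)^j$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1: families of lines.}
Let $P(\eta)=(t(\eta),x(\eta))$ be a curve with $t=t(0)\ge1$. We shall choose
velocities $v(\eta)$ and reparametrizations $s(\eta,\varsigma)$ such that
\[
s(0,\varsigma)=\varsigma,\qquad s(\eta,0)=0,\qquad s(\eta,t)=t(\eta).
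\]
Put $y(\eta)=x(\eta)-t(\eta)v(\eta)$, and
\[
L(\eta,\varsigma)=(s,y+sv),\qquad
\mathbb E(\varsigma,\eta,Y)=\partial_\varsigma s\;E\big(L+(0,Y)\big).
\]
The deviation of the backward characteristic from this line solves
\begin{equation}\label{dev}
\partial_\varsigma Y=(\partial_\varsigma s)Z,\qquad
\partial_\varsigma Z=\mathbb E(\varsigma,\eta,Y),\qquad
Y=Z=0\ \text{ at }\varsigma=t .
\end{equation}
For constant $Y$, let
$\mathbb K(\eta,Y)=\int_{\varsigma}^{\varsigma'}\mathbb E$. This is an integral
of $E$ along a straight line. So Lemma \ref{kick} gives
$|\mathbb K|\les\lambda/\br\varsigma$ as long as $s\approx\varsigma$.

Differentiate \eqref{dev} $j$ times at $\eta=0$. The pair
$(Y_j,Z_j)=\partial_\eta^j(Y,Z)$ solves the system of Lemma \ref{Hill}. The term
$g$ is a sum of products $(\partial_\eta^i\partial_\varsigma s)Z_{j-i}$ with
$i\ge1$. The term $h$ is a sum of products
\begin{equation}\label{Faa}
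(\partial_\eta^i\nabla_Y^n\mathbb E)\,Y_{j_1}\cdots Y_{j_n},\qquad
i+j_1+\dots+j_n=j,\qquad i\ge1\text{ or }n\ge2 .
\end{equation}
For any $Q(\varsigma,Y)$ we have
$\int(\partial_\varsigma Q)(\varsigma,Y(\varsigma))\,d\varsigma
=[Q]-\int\nabla_YQ\cdot Y'$. Together with \eqref{Young}, this bounds the
integrals of \eqref{Faa} by
\begin{equation}\label{Faa2}
\lambda\,\sup\big(|\partial_\eta^i\nabla_Y^n\mathbb K|
+|\partial_\eta^i\nabla_Y^{n+1}\mathbb K|\big)\prod_l\|Y_{j_l}\|_{BV}.
\end{equation}

\textbf{Step 2: proof of (a).}
Let $P(\eta)$ be a line of unit speed. Use the \emph{simple family}
$v(\eta)=v$, $s=\varsigma t(\eta)/t$. Lemma \ref{kick} also controls two
derivatives of $\mathbb K$. Interpolation at scale $1/K$ then gives
\[
|\partial_\eta^i\nabla_Y^n\mathbb K|
\les\lambda^2\br v^iK^{(i+n-2)_+}/\br\varsigma .
\]
By induction, \eqref{Faa2} and Lemma \ref{Hill} yield
$|Y_j|+\br\varsigma|Z_j|\les\lambda^{C(2j-1)}\br v^jK^{j-1}$. The constant $C$
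does not grow with $j$, because $2i+n-1\ge\frac12(i+n)$ in \eqref{Faa}. Now
\begin{equation}\label{frep}
f=\big[\mu(v+Z)+\eps f_{in}(y+Y,v+Z)\big]_{\varsigma=0}-\mu(v),\qquad
f_{lin}=-\nabla\mu(v)\cdot\int_0^t\mathbb E(\varsigma,\eta,0)\,d\varsigma .
\end{equation}
So $f$ and $f_{lin}$ satisfy the bound in (a) with an extra factor $\mu^{1/2}$.
For $t\le1$ the same induction works with Gronwall's inequality. The term
quadratic in $E$ is immediate, here and in (b).

\textbf{Step 3: reductions for (b).}
The first claim follows from the decay of $E$, $f_{in}$ and $\mu$. For the
second, Step 2 shows that velocities $|v|\ge\lambda$ are negligible. So we insert
$\chi(v/\lambda)$ in the integral defining $\sigma[E]$. It suffices to construct
a family for which, when $|Y|\le\lambda$ and $|\eta|\le(\ell M^C)^{-1}$,
\begin{equation}\label{goal}
|\partial_\eta^i\nabla_Y^n\mathbb E|\les(\ell T)^C(\ell M^C)^iK^n ,
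\end{equation}
and for which the $i$-th derivatives of $v(\eta)$, $y(\eta)/\br{y(0)}$,
$\partial_\varsigma s$ and $\det(\partial v(\eta)/\partial v)$ are
$O((\ell M^C)^i)$. Indeed, interpolation then gives
$|\partial_\eta^i\nabla_Y^n\mathbb K|\les
\lambda^2(\ell M^C)^iK^n/\br\varsigma$. The induction of Step 2 gives
$|Y_j|+\br\varsigma|Z_j|\les M^{C(2j-1)}\ell^j$. We conclude by \eqref{frep} and
the change of variables $v\mapsto v(\eta)$.

If $|P|\ge\lambda^2T$, the simple family works. The whole segment then lies
outside $\cC_{5r}$ with $|L|\approx|P|$, and
$|\partial_\eta^iL|\les\lambda|P|$.

\textbf{Step 4: a family that preserves the phase.}
Let $|P|\le\lambda^2T$. Call a function of $(\eta,y,v,s)$ \emph{tame} if any $i$
derivatives among $\partial_\eta$, $\br y\nabla_y$, $\nabla_v$, $s\partial_s$
are $O(M^{C(i+1)})$. A dot denotes $\partial_\eta$. Put
$\Delta=\dot x-\dot tv$, so that $\dot y=\Delta-t\dot v$.

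Let $\zeta(u)$ equal $1$ on $\cC^{4K}$ and vanish outside $\cC^{6K}$. Let
$s_*,u_*,k_*$ refer to the line $y+sv$. We take for $v(\eta)$ the flow of
\[
\dot v=b_0+(1-\chi(2y))\,\zeta(u_*)\,
\frac{k_*\cdot(\Delta-(t-s_*)b_0)}{(t-s_*)|k_*|^2}\,k_*,\qquad
b_0=\frac{t\Delta}{t^2+|y|^2}.
\]
The second term is zero if there is no tangency. It is designed so that
\begin{equation}\label{crit}
k_*\cdot(\dot y+s_*\dot v)=0\qquad\text{if }|y|\ge1\text{ and }\zeta(u_*)=1 .
\end{equation}

We check that this term is $|y|/t$ times a tame function. By \eqref{phi} and
the implicit function theorem, $s_*/|y|$, $u_*$ and $k_*/|k_*|^2$ are tame. So
is $|y|^{-1}$ times
$\Delta-(t-s_*)b_0=\Delta(|y|^2+ts_*)/(t^2+|y|^2)$. If $P\notin\cC^{8K}$, then
$|u(t)-u_*|\gtrsim1/K$, and hence $|t-s_*|\gtrsim t/M$. If $P(\eta)$ lies in a
leaf, then $s_*\approx t\les|y|$. In that case $d\Theta(P)\dot P=0$ and
$d\Theta(P_*)(1,v)=0$ at the tangency point $P_*$, so
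\[
k_*\cdot\Delta=\big(d\Theta(P_*)-d\Theta(P)\big)\dot P .
\]
This is $t-s_*$ times a tame function, by Taylor's formula along the line. In
both cases $\dot v$, $\dot y/\br y$ and the divergence
$(\nabla_v-t\nabla_y)\cdot\dot v$ are tame.

Next let $\zeta_1(u)$ equal $1$ on $\cC^{2K}$ and vanish outside $\cC^{3K}$. Put
$\zeta_2=\zeta_1(u(s))(1-\chi(s/2))$, and solve
\[
\dot s=(1-\zeta_2)\frac{s\dot t}{t}
-\zeta_2\,\frac{\nabla_x\Theta(s,y+sv)\cdot(\dot y+s\dot v)}{\phi'(s)} .
\]
On the support of $\zeta_2$, either $|\phi'|\gtrsim1/K$, or there is a nearby
tangency where \eqref{crit} holds. In the latter case the numerator vanishes at
the simple zero of $\phi'$. Thus $\dot s/s$ is tame. At $s=t$ the right side
equals $\dot t$: either $\zeta_2=0$, or $\dot P$ is tangent to a leaf and
$\nabla_x\Theta\cdot\Delta=-\dot t\phi'$. So $s(\eta,t)=t(\eta)$, as required.

We now have $|\partial_\eta^iL|\les M^{Ci}\br L$, and
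$\partial_\eta\Theta(L)=0$ wherever $\zeta_2=1$. If $|L|\le M^3$, then
\eqref{goal} follows from the bounds on $\partial^\beta E$. If $L+(0,Y)$ lies
outside $\cC^K$, it follows from the fields $P_i\partial_j$. Otherwise
$\zeta_2=1$ near $L$. Both coordinates $(\Theta,u)$ of $L+(0,Y)$ then have $i$-th
derivatives $O(M^{Ci})$. Since $\partial_\Theta$ costs $K$ and $\partial_u$
costs $\ell$, \eqref{goal} holds again.
\end{proof}

\subsection{Smoothing along characteristics}

Let $\|\cdot\|_*$ be the norm of $\dot H^{-1/2+\theta}(\R)$. Indicators of
intervals are uniformly bounded multipliers on this space. For functions
supported in $[0,4T]$ and disjoint intervals $I$ we therefore have
\begin{gather}
\|g\varphi\|_*\les\|g\|_{BV}\|\varphi\|_*,\qquad
\sum_I\|1_I\varphi\|_*^2\les\|\varphi\|_*^2,\qquad
\Big|\int_I\varphi\Big|\lea\|\varphi\|_*,\label{s1}\\
\Big|\iint_{s<t}g(t-s)\varphi(s)\psi(t)\,ds\,dt\Big|
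\lea\|g\|_{BV[0,4T]}\|\varphi\|_*\|\psi\|_* .\label{s2}
\end{gather}
The square sum follows by duality from the Gagliardo formula for
$\dot H^{1/2-\theta}$. For \eqref{s2}, note that the Fourier transform of
$1_{[0,4T]}g$ is $O(\|g\|_{BV}\min(T,|\tau|^{-1}))$.

Sets of characteristics carry Liouville measure. Put
$\|R\|_\cK=\|(|\xi|^{-1/2+\theta}+|\xi|^{1/4})\cF R\|_{L^2}$.

\begin{lemma}\label{Kato}
Let $I=[S,2S]$ with $2\le S\le2T$, or $I=[0,2]$ with $S=1$. Let $\Omega$ be a
set of characteristics of speed $\les T^\theta$. Then
\[
\big\|\,\|1_IR(s,X(s))\|_*\big\|_{L^2(\Omega)}\lea\|R\|_\cK .
\]
The bound gains a factor $\varrho\le1$ if $\br{X(0)}\le\varrho S$ on $\Omega$.
It gains a further factor $\nu^{-1/8}$ if $R$ has spatial frequencies
$|k|\ge\nu\ge1$.
\end{lemma}

\begin{proof}
For straight lines with velocities in a set $A$, Plancherel's theorem gives
\begin{equation}\label{avg}
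\int_A\!\int\|R(s,y+sv)\|_*^2\,dy\,dv
=c\int|\cF R|^2\int_A|\tau+k\cdot v|^{-1+2\theta}\,dv\,d\xi .
\end{equation}
For $A=\{|v|\lea\varrho\}$ the inner integral is
$\lea\varrho^2|\xi|^{-1+2\theta}$. With $\varrho=1$ this proves the first claim
for lines, with the norm of $\dot H^{-1/2+\theta}(\R^4)$ on the right.

The map $(s,x)\mapsto(S^2/s,Sx/s)$ sends the line $(y,v)$ to the line
$(Sv,y/S)$, and this preserves measure. On $s\approx S$, $|x|\lea S$, it
distorts the Sobolev norms in $\R$ and $\R^4$ by $\lea1$. So \eqref{avg} also
gives the factor $\varrho$ for lines with $|y|\lea\varrho S$.

For characteristics, let $R_\nu$ have spatial frequency $\approx\nu>1$, or
$\les\nu=1$. Cut $I$ into $\lea\nu$ intervals $J$, on each of which the deviation
$Y$ from a tangent line has $\nu\|Y\|_{BV(J)}\le1$. Passing to the tangent line
preserves measure, and changes $y$ by $\lea1$. Expand
\begin{equation}\label{Tay}
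R_\nu(s,y+sv+Y)=\sum_\alpha\frac{Y^\alpha}{\alpha!}\,
\partial_x^\alpha R_\nu(s,y+sv)
\end{equation}
and use \eqref{s1}. This settles $\nu=1$. For $\nu>1$, each $J$ contributes
$\lea\varrho\,\nu^{-1/2+\theta}\|1_JR_\nu\|_{L^2}$. The sum over $J$ is
$\lea\varrho\,\nu^\theta\|R_\nu\|_{L^2}$, and we can sum over $\nu$.
\end{proof}

\subsection{A Lipschitz estimate with decay}\label{S:Lip}

\begin{proposition}\label{Lip}
There is an absolute $c_0>0$ such that, for admissible fields $E^0,E^1$,
\[
\|\chi_T(\sigma[E^1]-\sigma[E^0])\|_{\cY_T}
\les\eps^{c_0}T^{-c_0}\|\chi(t/2T)(E^1-E^0)\|_{\cX_T}.
\]
\end{proposition}

\begin{proof}
By convexity it suffices to bound the derivative of $\sigma$ at an admissible
$E$, in a direction $R$, tested against $\chi_T\psi$. We normalize
$\|R\|_{\cX_T}=\|\psi\|_{\cX_T}=1$. Both functions then have
$H^{1/4}_{t,x}$ norm $\les T^{1/2}$. So the term quadratic in $E$ contributes
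$\lea\eps T^{-1/2}$.

Let $\cT=\partial_t+v\cdot\nabla_x$ and $\cT_E=\cT+E\cdot\nabla_v$. It remains to
bound
\begin{equation}\label{pair}
\iiint(h-h_{lin})\,g(v)\,\chi_T\psi\,dx\,dv\,dt,\qquad
\cT_Eh=-R\cdot\nabla_vF,\quad\cT h_{lin}=-R\cdot\nabla\mu .
\end{equation}
Here $g$ is a polynomial, and $h$, $h_{lin}$ vanish at $t=0$.

A crude bound is $T^C\eps^{1/8}$. To see this, split $R$ and $\psi$ at
$|k|=\eps^{-1/2}/T$. For high frequencies use the $H^{1/4}$ bound and
Cauchy--Schwarz. For low frequencies use \eqref{fb} and \eqref{Tay} with
$|Y|\les\eps T$. By taking a geometric mean, it is now enough to bound
\eqref{pair} by $T^{-c}$ for large $T$, with $c>0$ absolute.

\medskip\noindent\textbf{Step 1: speed shells.}
Decompose $F(0)$ and $\mu$ by a smooth partition of unity into shells
$|v|=n+O(1)$, and transport each piece by $\cT_E$. We keep the names $F,\mu,f$
for one piece. It is supported in $|v|\le n+2$. It satisfies Lemma \ref{Mom},
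and \eqref{fb} with $m=e^{-(1-2\theta)n^2/2}$ in place of $\mu^{1-\theta}$.
Shells with $n\ge T^\theta$ contribute $O(T^{-10})$ in total. So we fix
$n\le T^\theta$.

Let $R_{nr}$ be the part of $R$ with frequencies in
\[
\tfrac12\le|\tau|\le2,\qquad(n+3)|k|\le(1-\theta)|\tau| ,
\]
and define $\psi_{nr}$ in the same way. On this set $|\tau+k\cdot v|\gtrsim1$ for
$|v|\le n+3$. So $\cT^{-j}R_{nr}$ is smooth in $v$ there, and with its
$v$-derivatives it satisfies
\begin{equation}\label{nr}
\|\cT^{-j}R_{nr}\|_{L^\infty_tL^2_x}\lea1,\qquad
\|\cT^{-j}R_{nr}\|_{L^2_{t,x}}\les T^{1/2}.
\end{equation}
Off this set, the formula for $\gamma$ gives
$w_T\gtrsim\max(1/T,m^{1+C\theta})$. This is where Landau damping enters.

Call a function \emph{resonant} if it is a sum $\sum g_j(v)R_j(t,x)$ with
\[
\sum_j\|g_j\|_{C^2}\,m^{1/2}\|R_j\|_\cK\lea1 .
\]
By the bound on $w_T$, the functions $\chi(t/2T)(R-R_{nr})$ and
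$g\chi_T(\psi-\psi_{nr})$ are resonant. Below, smooth dependence on $v$ is
reduced to such sums by Fourier series, at a cost $\lea1$.

Put $\Phi_2=(1-\chi(2t))\cT^{-2}R_{nr}$, $\Phi_1=\cT\Phi_2$ and
$\Psi=g\chi_T\cT^{-1}\psi_{nr}$. By \eqref{nr}, for $0\le t\le2T$,
\[
R=\cT\Phi_1+R_{res},\qquad g\chi_T\psi=\cT\Psi+\psi_{res},
\]
with $R_{res}$ and $\psi_{res}$ resonant.

\medskip\noindent\textbf{Step 2: normal forms.}
We have $\cT_E\nabla_vF=-\nabla_xF$ and
$\cT_E\partial_{x_j}F=-\partial_jE\cdot\nabla_vF$. Hence $h=h_0+h_1+h_2$, where
$h_1$, $h_2$ vanish initially and
\begin{gather*}
h_0=-\Phi_1\cdot\nabla_vF-\Phi_2\cdot\nabla_xF,\qquad
\cT_Eh_1=-R_{res}\cdot\nabla_vF,\\
\cT_Eh_2=\big((E\cdot\nabla_v)\Phi_1-(\Phi_2\cdot\nabla)E\big)\cdot\nabla_vF
+(E\cdot\nabla_v)\Phi_2\cdot\nabla_xF .
\end{gather*}
The function $h_{lin}$ splits in the same way, with no third term.

Label characteristics by their initial values $(y,v)$, and let $G(s)$ be
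$\nabla_vF$ along them. By \eqref{fb}, $\|G\|_{BV[0,S]}\lea m(1+S/\br y)$. The
factor $\varrho$ in Lemma \ref{Kato} compensates for $S/\br y$. Summing over
dyadic $S$ and $\br y$ gives
\begin{equation}\label{RG}
\big\|\,\|1_{[0,2T]}R_{res}\cdot G\|_*\big\|_{L^2}\lea m^{1/2},\qquad
\big\|\,\|\psi_{res}\|_*\big\|_{L^2}\lea m^{-1/2}.
\end{equation}
The second bound gains $T^{-a}$ on $|y|\les T^{1-a}$.

Also $\|\nabla_{x,v}F\|_{L^\infty_xL^2_v}\lea m$ by \eqref{fb}. Thus
$\|\cT_Eh_2(s)\|_{L^2}\lea m\br s^{-3/2}$, and on distant characteristics this
norm is $\les_amT^{-3/2}$. In particular $\|h(t)\|_{L^2_{x,v}}\lea1$.

The contribution of $\cT\Psi$ to \eqref{pair} is, after integration by parts,
\[
-\iiint fR\cdot\nabla_v\Psi-\iiint hE\cdot\nabla_v\Psi .
\]
The first term is $\lea T^{-2a}$ by Lemma \ref{Mom} and \eqref{nr}. The second is
$\lea T^{-1/2}$.

It remains to test against $\psi_{res}$. For $h_0$ minus its linear counterpart,
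move $\nabla_v$ off $f$ and use $\int(|f|+|\nabla_xf|)\,dv\lea m/T$. The result
is $\lea T^{-1/2}$. For $h_2$, use the last bound of \eqref{s1} along each
characteristic. Those with $|y|\le T^{1-a}$ give $\lea T^{-a}$, and the others
give $\les_aT^{-1/2}$.

\medskip\noindent\textbf{Step 3: the resonant form.}
We are left with $h_1$. By \eqref{s2}, \eqref{RG} and Lemma \ref{Kato}, we may
discard the characteristics with $|y|\les T^{1-a}$ and the frequencies
$|k|\ge T^a$. The error is $\lea T^{-a/8}$. We now write $R,\psi$ for single
terms of the resonant sums, and set
\[
\mathcal B=\iint\big(1-\chi(y/T^{1-a})\big)
\iint_{0<s<t}(R\cdot G)(s)\,\psi(t)\,ds\,dt\,dy\,dv .
\]
The functions are evaluated along the characteristic. Let $\mathcal B_{lin}$ be
the same expression with straight lines and $G=\nabla\mu(v)$.

Choose absolute constants $a\ll b\ll b'\ll1$, and put $L=T^{1-b}$ and
$\varrho=T^{-b'}$. We shall prove
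\begin{equation}\label{BB}
|\mathcal B-\mathcal B_{lin}|\les_aT^{-b/2},
\end{equation}
which completes the proof.

All characteristics are now distant. We have $G''=(\nabla E)^TG$, with
$G(0)=\nabla\mu(v)$ and $G'(0)=0$ up to $O(mT^{-10})$. By \eqref{dH},
$|G|+T|G'|\les_am$. The variation of the velocity is $\les_aT^{-1/2}$.

Decompose $\psi$ into pieces of spatial frequency $\approx\nu$, where
$L/4T\le\nu\les T^a$. The lowest piece contains all smaller frequencies too.
There are $O(\log T)$ pieces, so we fix one. Split the time integral into a
\emph{near} part, with the factor $\chi(\nu(t-s)/L)$, and a \emph{far} part. The
lowest piece has no far part.

\medskip\noindent\textbf{Step 4: the near part.}
Cut the range of $s$ into $O(T^b)$ intervals $I=[t_0,t_0+L]$. For one of them,
label characteristics by their position and velocity $(x,v)$ at time $t_0$. Let
$Y$ be the deviation from the tangent line at $t_0$. Only times $t$ in
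$I'=[t_0,t_0+L+2L/\nu]\cap[0,2T]$ occur, and
\[
\|Y\|_{BV(I)}+\nu\|Y\|_{BV(I')}+m^{-1}\|G-G(t_0)\|_{BV(I)}\les_aT^{-b}.
\]
By \eqref{Tay}, \eqref{s1}, \eqref{s2} and \eqref{avg}, we may replace the
characteristic by its tangent line, $G$ by $\nabla_vF(t_0,x,v)$, and $y$ by
$x-t_0v$. The error is $T^{-b}A_I$, where $\sum_IA_I^2\les_a1$ by the square sum
in \eqref{s1}.

The difference from $\mathcal B_{lin}$ is now an integral over lines with the
factor $\nabla_vf(t_0,x,v)$. Integrate by parts in $v$ at fixed $x$. The
derivative costs $\les_aL$ on $R$, on $\psi$ and on the cutoff, while
$|f|\les_am/T$. This again gives $T^{-b}A_I$. By Cauchy--Schwarz the sum over $I$
is $\les_aT^{-b/2}$.

\medskip\noindent\textbf{Step 5: the far part, transverse frequencies.}
Return to the initial labels, and put $Y=X-y-sv$. Let $s_*,u_*,k_*$ refer to the
line $y+sv$. Set
\[
\Xi(t,y,v)=\zeta(u_*)\,H\big((t-s_*)/L\big).
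\]
Here $\zeta=1$ for $|u|\le3r$ and $\zeta=0$ for $|u|\ge4r$, while $H=0$ on
$(-\infty,1]$ and $H=1$ on $[2,\infty)$. We put $\Xi=0$ if there is no tangency.

Where $\Xi\ne1$, either the characteristic has no window before time $2T$, or
$t\le s_*+2L$. In both cases \eqref{dk} gives
\[
\|Y\|_{BV[0,t]}+m^{-1}\|G-\nabla\mu(v)\|_{BV[0,t]}\les_aT^{-b}.
\]
So the parts of $\mathcal B$ and $\mathcal B_{lin}$ with the factor $1-\Xi$
differ by $\les_aT^{-b}$. We bound the two parts with the factor $\Xi$
separately. We treat $\mathcal B$; the linear case is $Y=0$, $G=\nabla\mu(v)$.

The key point is that the kick varies slowly in directions orthogonal to $k_*$.
Let $e\perp k_*$ and $|e|\le1$. In the chart,
\[
e\cdot\nabla_x=\frac{e\cdot\nabla\Theta}{\Theta_t}\,\partial_t+O(1/t)\,\Gamma .
\]
The first coefficient has $BV$ norm $\les_aT^{-1/3}$ on $\cJ$. So \eqref{adm} and
\eqref{dk} give $|\int_Ie\cdot\nabla\partial^\beta E|\les_aT^{-7/6}$ along the
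characteristic, for \emph{every} interval $I\subset[0,2T]$ and $|\beta|\le1$. Let
$\cD$ be $e\cdot\nabla_v$ or $Te\cdot\nabla_y$. Differentiate the equations for
$Y$ and then for $G$, and use \eqref{dH}. We obtain
\begin{equation}\label{trans}
\|\cD Y\|_{BV}+m^{-1}\|\cD G\|_{BV}+\|\cD V\|_{BV}\les_aT^{5/6}.
\end{equation}
For the velocity $V$ we used only $\int|\nabla E||\cD X|\,ds\les_aT^{1/2}$.

Take a partition of unity $\eta_j$ on the sphere, adapted to caps of radius
$\varrho$ with centers $\omega_j$. Let $\pi_j(\hat k)$ equal $1$ within
$10\varrho$ of $\pm\omega_j$, and vanish beyond $20\varrho$. Put
\[
\psi^\parallel=\sum_j\eta_j(\hat k_*)\,\pi_j(-i\nabla)\psi .
\]
Let $e_1,e_2,e_3$ be the projections of the coordinate vectors onto
$k_*^\perp$. On the frequencies of $\psi-\psi^\parallel$, the projection of $k$
onto $k_*^\perp$ has length $\gtrsim\varrho\nu$. Therefore
$\psi-\psi^\parallel=\sum_ie_i\cdot\nabla_x\psi^i$, with multipliers that are
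smooth in $\hat k_*$. Expand them in Fourier series in $\hat k_*$. At a cost
$\varrho^{-C}$ we may then assume that $\psi^i$ does not depend on $\hat k_*$ and
that $\|\psi^i\|_\cK\les\nu^{-1}\|\psi\|_\cK$.

With $\cD_s=e_i\cdot(\nabla_v-s\nabla_y)$ we have $\cD_sX(s)=\cD_sY(s)$ and
\[
(e_i\cdot\nabla\psi^i)(t,X(t))
=\frac{\cD_s\big[\psi^i(t,X(t))\big]-\cD_sY(t)\cdot\nabla\psi^i(t,X(t))}{t-s}.
\]
Integrate by parts in $(y,v)$. By \eqref{trans}, $\cD_s$ costs $\les_aT^{5/6}$ on
$R$, on $G$ and on the functions of $V$. It costs $\les_aT^b\varrho^{-C}$ on the
cutoffs and on $e_i$. Each new factor is a sum of products of a $BV$ function of
$s$ and a $BV$ function of $t$. The kernel $(1-\chi(\nu(t-s)/L))/(t-s)$ has $BV$
norm $\les\nu/L$. By \eqref{s2} and Lemma \ref{Kato}, $\psi-\psi^\parallel$
contributes
\[
\les_a\varrho^{-C}T^{5/6}/L\le T^{-b}.
\]

\medskip\noindent\textbf{Step 6: the far part, parallel frequencies.}
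By \eqref{s2} and \eqref{RG}, it suffices to show that
\begin{equation}\label{par}
\big\|\,\|\Xi\psi^\parallel\|_*\big\|_{L^2}^2
\les T^{Cb}\varrho\,\|\psi\|_{L^2}^2 .
\end{equation}
Each characteristic meets $O(1)$ of the $\eta_j$. Fix $j$, and sort its
characteristics into $O(1/\varrho)$ classes with $|s_*-s_l|\le\varrho T$. Since
$\Theta$ is radial, the tangency point is parallel to $k_*$. So, within one
class, every tangent line has a position $x_l$ at time $s_l$ in the cylinder
\[
|x_l|\les_aT,\qquad|x_l\times\omega_j|\les_a\varrho T .
\]
Moreover $t-s_l\ge L/2$ on the support of $\Xi$.

Reduce to tangent lines by \eqref{Tay}, using $\les_a1$ time intervals. Then
apply the map
\[
(t,x)\mapsto\Big(\frac{T^2}{t-s_l},\frac{Tx}{t-s_l}\Big).
\]
It sends such a line to a line with velocity $x_l/T$, preserving measure. It
distorts $\|\cdot\|_*$ and the $L^2_{t,x}$ norm by at most $T^{Cb}$. At fixed
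time it is a dilation. So the spatial frequencies of $\pi_j\psi$ stay within an
angle $20\varrho$ of $\pm\omega_j$, and have length $\gtrsim T^{-2b}$.

Planes orthogonal to these frequencies cut the cylinder of velocities in sets of
area $\les_a\varrho^2$. By \eqref{avg}, the class contributes
$\les T^{Cb}\varrho^2\|\pi_j\psi\|_{L^2}^2$. Summing over $l$ and $j$ gives
\eqref{par}. Since $b\ll b'$, this proves \eqref{BB}.
\end{proof}

\section{Decomposition and scattering for the nonlinear solution}
\subsection{Construction of the solution}\label{S:fix}

For $\sigma\in\eps\cS$, let $E$ be the field generated by $\sigma[0]+\sigma$, as
in Proposition \ref{Lin}. Put $\cN(\sigma)=\sigma[E]-\sigma[0]$. We may assume
$c_0\le1/4$.

\begin{proposition}\label{close}
The map $\cN$ sends $\eps\cS$ into $C\eps^{1+c_0}\cS$.
\end{proposition}

\begin{proof}
Fix $T$. Write $N=\chi_T(\sigma[E]-\sigma[0])$ and
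$N^\ell=\chi_T(\sigma[E^\ell]-\sigma[0])$. Propositions \ref{Lin} and \ref{Lip}
give
\begin{equation}\label{NN}
\|N\|_{\cY_T}\lea\eps^{1+c_0}T^{-c_0},\qquad
\|N-N^\ell\|_{\cY_T}\lea\eps^{1+c_0}T^{-c_0}\ell^{-9/4}.
\end{equation}
Integrate $E\cdot\nabla_vf$ along straight lines, and use \eqref{fb}. Far from
the origin use instead the last bound of Proposition \ref{Lin}, which passes to
$\nabla_vf$ through the Jacobian of the flow. This gives
\begin{equation}\label{Nsup}
|N|+|N^\ell|\les\eps^2T^3,\qquad|N|\les\eps^2T^C\br x^{-22/5}.
\end{equation}

For each $\ell'$, with $K'=\ell'^{\,\delta}$, we construct $\Sigma_{\ell'}$ such
that
\begin{equation}\label{appr}
\|N-\Sigma_{\ell'}\|_{\cY_T^-}\les\eps^{1+c_0}\ell'^{-9/4}.
\end{equation}
It will have the support of an atom of type $(T,\ell')$, and will satisfy the
pointwise bounds of such an atom with a factor $O(\eps^2)$. The differences
$\Sigma_{\ell'}-\Sigma_{\ell'/2}$ are then the required atoms. Let $A$ be a large
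absolute constant.

\textbf{Case 1: $\ell'\le T^{c_1}$.}
Take $\Sigma_{\ell'}=0$ and use \eqref{NN}. The same choice covers any fixed
finite set of pairs $(T,\ell')$. So we may assume that $T$ is large in Case 2,
and that $\ell'$ is large in Case 3.

\textbf{Case 2: $T^{c_1}<\ell'\le T^A$.}
Take $\ell\approx\ell'T^{-c_1}$ and $K=\ell^\delta$. Since
$\frac94c_1<c_0$, the difference $N-N^\ell$ obeys the bound in \eqref{appr}.
Proposition \ref{Reg} applies to $E^\ell$. It shows that, up to a factor
$(\ell T)^C$, each $\partial$ on $N^\ell$ costs $K''=K\lambda^C$. Each
$\partial_{u_j}$, and each $|P|\partial$ outside $\cC^{K''}$, costs
$\ell''=\ell(K\lambda)^C$. Because $\delta$ is small and $\theta=\delta^3$,
\[
\lambda^2K''\le K',\qquad\lambda^2\ell''\le\ell' .
\]

Discard the negligible part $|x|\gtrsim\ell''T$. Split the rest into a piece
supported in $\cC^{2K''}$, and pieces outside $\cC^{K''}$ on which
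$|P|\approx d$ with $d$ dyadic. Mollify the first piece at scale $1/K'$ in
$\Theta$, and at scale $1/\min(\ell',K'T)$ in each $u_j$. Mollify the others at
scale $1/\min(K',\ell'/d)$ in each Cartesian variable. Let $\Sigma_{\ell'}$ be
the sum.

It has the required support. Its derivative bounds follow from
$\sup|N^\ell|$ alone, with constants that depend only on the mollifiers. This
fixes $C_{j\beta}$. We use compactly supported mollifiers with $n$ vanishing
moments. The error is then $\les(\ell T)^C\lambda^{-n}$ pointwise. It is also
$\les\eps^2T^3$ by \eqref{Nsup}. For $n$ large, depending only on $\theta$ and
$A$, a geometric mean bounds its $\cY_T$ norm by $\eps^{3/2}T^{-3A}$. This gives
\eqref{appr}.

\textbf{Case 3: $\ell'>T^A$.}
Let $\mathcal M$ be a space-time mollifier at scale $1/K'$ that averages over
later times only. Put
$\Sigma_{\ell'}=1_{t\ge0}\,\chi(x/\ell'^{\,9/10})\,\mathcal MN$. Each $\Gamma$
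costs at most $(T+\ell'^{\,9/10})K'\le\ell'$, so the pointwise bounds hold. By
\eqref{Nsup}, the spatial cutoff causes an error
$\les\eps^2T^C\ell'^{-5/2}$. This is acceptable when $A$ is large.

It remains to bound $(1-\mathcal M)N$. The factor $1_{t\ge0}$ matters only for
$T=1$, and it is bounded on $\cY_1^-=H^{-3/8}$. Take
$\ell\approx\ell'^{\,1-\delta/100}$. Then
\[
\|(1-\mathcal M)(N-N^\ell)\|_{\cY_T^-}
\les K'^{-1/8}\|N-N^\ell\|_{\cY_T}\les\eps^{1+c_0}\ell'^{-9/4}.
\]
By Proposition \ref{Reg}(a), each $\partial$ on $N^\ell$ costs
$\ell^\delta\lambda^C\le K'/\lambda$. Also $N^\ell$ decays rapidly for
$|x|\ge\ell^3$, as $E^\ell$ does. So $(1-\mathcal M)N^\ell$ is bounded as in Case
2.
\end{proof}

Give $\eps\cS$ the distance $\sup_T\|\chi_T(\sigma-\sigma')\|_{\cY_T^-}$. This
space is complete, by the Arzel\`a--Ascoli theorem applied to each atom. By
\eqref{res} and Proposition \ref{Lip}, the Lipschitz constant of $\cN$ is
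$\les\eps^{c_0}\sup_TT^{-c_0}(\log2T)^{3/2}$. So for small $\eps$ there is a
fixed point, and it lies in $C\eps^{1+c_0}\cS$. Its field solves \eqref{fix} and
is admissible. It therefore defines a global classical solution of \eqref{VP}.

\subsection{Extraction of the Klein--Gordon wave}

\begin{proof}[Proof of Theorem \ref{T1}]
The source of $E$ lies in $C\eps\cS$, and that of $E-\eps E_{lin}$ lies in
$C\eps^{1+c_0}\cS$. So it suffices to decompose the field of an element of
$\cS$. We treat $B_{in}/\eps$ as one more atom of type $(1,1)$.

For an atom $\sigma$ of type $(T_0,\ell_0)$, with field $E_\sigma$, define
\[
\widehat U_\sigma(k)=\chi\big(k\sqrt{\log4T_0}/\nu_0\big)\,
\operatorname*{Res}_{z=p(k)}\tilde E_\sigma(z,k),
\]
where $\nu_0$ is a small absolute constant. In $\cW$ we have
$\gamma\les T_0^{-10}$ on the support of the cutoff, and $\gamma\gtrsim T_0^{-C}$
where the cutoff differs from $1$.

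\textbf{Step 1: size of the profile.}
On the support of the cutoff, $w_{T_0}\les|\tau-\omega|+1/T_0$. By the time
support of $\sigma$ and Cauchy--Schwarz, $\cF\sigma(\omega(k),k)$ has $L^2_k$
norm $\les\ell_0^{-9/4}$ there. Its $k$-derivatives are the fields
$\partial_q$ on $\Lambda=1$. Lemma \ref{dual} (or the compact support, if
$T_0=1$) and interpolation bound its $H^2_k$ norm by
$\ell_0^{2-9/4+C\delta}$. Here we used $T_0\le\ell_0^{1/c_1}$.

The same holds for $(t/T_0)^j\sigma$, with a factor $C^j$. By \eqref{pole} and
interpolation, $T_0(p-i\omega)$ is bounded in $C^2$ on this set. Expanding
$e^{-t(p-i\omega)}$ in a power series gives the same bound for
$\tilde\sigma(p(k),k)$. The remaining factors of the residue are Lipschitz, with
second derivatives $O(1/|k|)$. They preserve $H^2$ by Hardy's inequality. Thus
\[
\|U_\sigma\|_{L^1}\les\|\widehat U_\sigma\|_{H^2}\les\ell_0^{-1/8}.
\]
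There are $O(\log2\ell_0)$ atoms for each $\ell_0$. So $U=\sum U_\sigma$
converges in $L^1$, and \eqref{disp} gives the $L^\infty$ bound on $E_{KG}$.
Since $\widehat U$ is bounded, \eqref{pole} gives the $L^2$ bound: only the ball
$|k|\les(\log t)^{-1/2}$ contributes.

\textbf{Step 2: the remainder.}
Let $t\approx T$ be large, and let $\kappa_1>0$ be a small absolute constant.
First consider the atoms with $\ell_0>T^{\kappa_1}$. By \eqref{tele} and Lemma
\ref{KS}, their fields sum to $O(T^{-3/2-\kappa_1/4})$ in $L^\infty$ and to
$O(T^{-\kappa_1})$ in $L^2$. Their profiles sum to $O(T^{-\kappa_1/9})$ in $L^1$.

For the other atoms, $T_0\le T^{C\kappa_1}$. Subtract from $\tilde E_\sigma$ the
term $\widehat U_\sigma(k)/(z-p(k))$ and the conjugate polar term. This removes
$2\Re\,e^{tp(-i\nabla)}U_\sigma$ from $E_\sigma$. On $\Re z=1/T$, the second
$\tau$-derivative of what remains has $L^1_\tau$ norm
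$\les T^{C\kappa_1}\br k^{-4}$. There are three regions to check.
\begin{itemize}
\item Outside $\cW$, use Lemma \ref{Lw} and $\int|k|[\xi]^{-2}d\tau\les1$.
\item In $\cW$, the part carrying the cutoff has lost its pole. Indeed
$D/(z-p)$ is nonzero, with bounded $z$-derivatives, for $\Re z\ge-|k|$. The first
three $z$-derivatives of $\tilde\sigma$ are $O(T^{C\kappa_1})$ for
$\Re z\ge\Re p$.
\item On the rest of $\cW$ we have $|D|\gtrsim\gamma\gtrsim T_0^{-C}$.
\end{itemize}
Two integrations by parts in $\tau$ bound the remainder by $T^{-2+C\kappa_1}$ in
$L^2_x\cap L^\infty_x$. For small $\kappa_1$ this proves the theorem, with
$\kappa=\min(c_0,\kappa_1/9)$.
\end{proof}

\subsection{Scattering of the distribution function}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $g(t,y,v)=F(t,y+tv,v)$, and let $T\le t\le2T$ with $T$ large. If
$|y|\ge T^{1/2}$, then \eqref{fb} gives $|g(t)-g(T)|\lea\eps T^{-1/2}$.

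Otherwise, consider the characteristic through $(t,y+tv,v)$. It has
$|X-sV|\les T^{1/2}$ for $s\le4T$, whereas $|X-sV|\gtrsim s$ at a tangency. So
its window does not meet $[T,2T]$. By Lemma \ref{kick}, between times $T$ and $t$
the velocity changes by $\lea\eps T^{-7/6}$, and $X-sV$ changes by
$\lea\eps T^{-1/6}$.

By \eqref{fb}, $|\nabla_yg(T)|\lea1$ and $|\nabla_vg(T)|\lea T$. Since $F$ is
constant along characteristics, $|g(t)-g(T)|\lea\eps T^{-1/6}$. Summing over
dyadic $T$ proves the theorem.
\end{proof}

\end{document}
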